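\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\ee}{{\bf e}}
\newcommand{\G}{{\bf G}}
\newcommand{\cc}{{\bf c}}
\newcommand{\ep}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{question}{Question}

\begin{document}
\title{Cyclotomic zeros of forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Our subject is the number of variables needed to ensure that a system of
forms over a number field has a zero in a cyclotomic extension. We start
with the background to the problem.

Let $\Q^{\rm ab}$ be the field generated by all roots of unity. Artin
\cite[Preface]{Artin} conjectured that this is a $C_1$ field, that is, that
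a form of degree $d$ in $n$ variables over $\Q^{\rm ab}$ has a non-trivial
zero whenever $n>d$. The corresponding local statement is a theorem of Lang
\cite{Lang}, but the conjecture itself is open. That some condition
$n>n_0(d)$ suffices follows from the work of Brauer \cite{Br} and Peck
\cite{Peck}. Wooley \cite{W} showed that $r$ forms of degree $d$ over any
totally imaginary number field have a common non-trivial zero if
\[n>r^{2^{d-1}}\exp(2^dd).\]
Even if arbitrary solvable extensions are allowed, the bound given by this
method is doubly exponential in $d$, see Wooley \cite{W2}. More recently
Lampert, Snowden and Ziegler \cite{LSZ} have bounded the codimension of the
Zariski closure of the zeros by $A(d)r^{B(d)}$, with unspecified $A(d)$
and $B(d)$.

We shall show that, for cyclotomic zeros, one exponential can be removed.
\begin{theorem}\label{main}
There is an absolute constant $A$ with the following property. Let $K$ be a
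number field and let $F_1,\ldots,F_r\in K[x_1,\ldots,x_n]$ be forms of
positive degrees at most $d$. If
\[n>2^{Ad^7}r^{10d^4}\]
then the forms have a common non-trivial zero over $K(\zeta)$, for some root
of unity $\zeta$.
\end{theorem}
In particular a form of degree $d$ in more than $2^{Ad^7}$ variables over
$\Q^{\rm ab}$, or over the solvable closure of $\Q$, has a non-trivial zero.
We have not tried to optimize the exponents.

The forms in Theorem \ref{main} may be arbitrarily singular, so the circle
method does not apply to them directly. The standard remedy, due to Schmidt
\cite{Sch}, is to replace a form which is a short sum of products by some of
the factors. The ``strength'' of a form $F$ modulo a homogeneous ideal $I$ is
the least $s$ for which $F\equiv A_1B_1+\ldots+A_sB_s\pmod{I}$, with forms
$A_i,B_i$ of positive degree. Lampert and Ziegler \cite{LZ} observed that
Schmidt's process becomes efficient if one works modulo the forms of lower
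degree. However the resulting systems have a few forms of high degree, whose
strength may be far smaller than the number of forms of low degree. The
theorems of Birch \cite{Birch}, Schmidt \cite{Sch}, and Browning and
Heath-Brown \cite{BHB} do not cover this situation. In \cite{LSZ} the
difficulty is avoided by passing to a large linear space on which the forms
of low degree vanish. A space of dimension $k$ is subject to roughly $k^e$
conditions for each form of degree $e$, and these losses are compounded at
every stage of the induction.

We shall instead develop the circle method for such systems directly. Let
$d\ge2$ and $L=\lceil\log_2d\rceil$. For $1\le b\le L$ we say that a degree
$e$ lies in ``band $b$'' if $2^{b-1}<e\le2^b$. Given $R$ we put
\[R_L=R,\qquad R_{b-1}=R_b^{10}\quad(1\le b\le L).\]
A system of forms with degrees between $2$ and $d$ will be called
``$R$-regular'' over a given field if, for each $b$,
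\begin{enumerate}
\item[(i)] at most $R_b$ of the forms have degree greater than $2^{b-1}$;
\item[(ii)] for each $e$ in band $b$, every non-trivial linear combination of
the forms of degree $e$ has strength greater than $R_b^8$, modulo the ideal
generated by the forms in the lower bands.
\end{enumerate}

\begin{theorem}\label{HL}
There is an absolute constant $A_0$ with the following property. Let $K$ be a
number field of degree $m$, with ring of integers $\OO$. Let
$X\subseteq\mathbb{A}^n$ be defined by an $R$-regular system over $K$, where
$R\ge2^{A_0d^3}$, and let $D$ be the sum of the degrees. Let $W$ be a product
over the infinite places of smooth non-negative functions of compact support,
with $W(0)>0$. Then $X$ is a geometrically integral complete intersection, and
\[\sum_{x\in X\cap\OO^n}W(x/P)=(c_X+o(1))P^{m(n-D)}\]
as $P\to\infty$. The constant $c_X$ is positive if $X$ has a non-singular
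point over every completion of $K$.
\end{theorem}

The essential feature is that each band raises the number of forms only to a
fixed power, while there are only $O(\log d)$ bands. In proving the theorem we
never consider more than $O(d^2)$ vectors at a time. Theorem \ref{main}
follows once we know that $X$ has non-singular points over unramified
extensions of the completions of $K$. We are unable to dispense with these
extensions.
\begin{question}
Does an $R$-regular system, with $R$ as in Theorem \ref{HL}, have a
non-singular zero at every finite place?
\end{question}
If so, Theorem \ref{main} would hold with $\zeta=1$ for totally imaginary $K$.
In that setting the examples of Lewis and Montgomery \cite{LM} show that
almost exponentially many variables can be necessary. There is no such
obstacle over $\Q^{\rm ab}$, and our bound is still a long way from Artin's.
\begin{question}
Is $\Q^{\rm ab}$ a $C_i$ field for some $i$?
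\end{question}

Two conventions will be in force throughout. The letter $C$ denotes a
quantity depending only on $d$, of size $2^{O(d^3)}$, which may change between
occurrences. We take $A_0$ so large that $R$ exceeds each of these. Implied
constants may depend on $K$, on the forms, on $R$, and on any other data which
are fixed as $P\to\infty$. They are uniform in all phases and in the
right-hand sides of all equations.

\section{Theorem \ref{HL} --- Preliminaries}\label{prelim}

In this section we state the exponential sum estimate on which everything
depends, and draw some consequences from it. Write
$K_\infty=K\otimes\mathbb{R}$, and let $|\alpha|$ be the largest modulus of
any coordinate of $\alpha$ in any embedding. Put
$\ee(\alpha)=\exp(2\pi i\,{\rm Tr}\,\alpha)$, and let $\|\alpha\|$ denote
distance from the inverse different $\mathfrak{d}^{-1}$. As in Skinner
\cite{Sk} and Frei and Madritsch \cite{FM} we use denominators in $\OO$. Thus
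$\M(T,Y)$ is the set of $\beta\in(K_\infty/\mathfrak{d}^{-1})^r$ such that
$\|q\beta\|\le T/Y$ for some non-zero $q\in\OO$ with $|q|\le T$. Its measure
is $O(T^m(T/Y)^{mr})$.

Let $\G_e$ be the vector consisting of the $r_e$ forms of degree $e$ in our
system. We use the same letter for a form and for its symmetric multilinear
form, which we may assume to have coefficients in $\OO$.

We shall work with tuples $x=(x_1,\ldots,x_k)$ of vectors in $\OO^n$, in which
each $x_i$ is assigned a ``size'' $P_i\ge1$. We write $\E f$ for the sum of
$f(x)$ over a box $|x_i|\ll P_i$, divided by $\prod P_i^{mn}$. A ``weight'' is
a smooth function of the $x_i/P_i$, whose support and derivatives are bounded
independently of $P$. A formal monomial $\mu=x_{i_1}\ldots x_{i_e}$ has size
$P_\mu=P_{i_1}\ldots P_{i_e}$, and we put
$\G_e(\mu)=\G_e(x_{i_1},\ldots,x_{i_e})$. A ``pattern'' $\pi$ is a combination,
with bounded integer coefficients, of monomials of the same degree $e$ and the
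same size $P_\pi$. We define $\G_e(\pi)$ by linearity.

A ``system of height $b$'' is a linearly independent set $\Sigma$ of patterns,
with degrees in bands $1,\ldots,b$, together with an equation
$\G_e(\pi)=c_\pi$ for each $\pi\in\Sigma$. We write $1_\Sigma$ for the
characteristic function of the solutions, and set
\[\Omega(\Sigma)=\prod_{\pi\in\Sigma}P_\pi^{mr_{\deg\pi}}.\]
Thus one expects $\E1_\Sigma$ to be about $1/\Omega(\Sigma)$. Let $\cc_b(x)$
be the list of all $\G_e(\mu)$ with $e$ in bands $1,\ldots,b$, and let
$\Omega_b$ be the value of $\Omega$ for the set of all these monomials. Then
$\cc_b(x)$ lies in a box with $O(\Omega_b)$ integral points, of which
$O(\Omega_b/\Omega(\Sigma))$ satisfy $\Sigma$.

Finally, a polynomial $\gamma(x)=\sum_\mu\gamma_\mu\cdot\G_{\deg\mu}(\mu)$ is
``$Q$-smooth'', with denominator $q$, if $q\in\OO$, $0<|q|\le Q$, and
$q\gamma_\mu\equiv\theta_\mu\pmod{\mathfrak{d}^{-1}}$ with
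$|\theta_\mu|\ll Q/P_\mu$ for every $\mu$. For integral $x$ and $v$ we then
have
\begin{equation}\label{smooth}
\ee(\gamma(x+qv)-\gamma(x))=
\ee\Big(\sum_\mu\theta_\mu\cdot\Delta_\mu(x,v)\Big),
\end{equation}
where $\Delta_\mu$ is the integral polynomial obtained by dividing the
increment of $\G_{\deg\mu}(\mu)$ by $q$.

We put $k_b=4d^2+2d(L-b)$ and $\ep_b=R_b^{-1/2}$. Since $k_b\le6d^2$, there
are at most $C$ monomials to be considered.
\begin{lemma}\label{weyl}
Let $1\le b\le L$ and $k\le k_b$. Suppose that $Q\ge P^{1/R_b^2}$ and
$Q^6\le P_i\le P$. Let $\mu$ be a monomial whose degree $e$ lies in band $b$,
and let $\beta\not\in\M(Q^{7d},P_\mu)$. Put
\[f(x)=w(x)\psi(x)\ee\big(\beta\cdot\G_e(\mu)+\phi(x)+\gamma(x)\big).\]
Here $w$ is a weight; $|\psi|\le1$ and $\psi$ is independent of at least one
of the vectors in $\mu$; $\phi$ is a polynomial over $K_\infty$ of degree at
most $e$, with no term of multi-degree $\mu$; and $\gamma$ is $Q$-smooth. Then
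for every $c$ we have
\[\E f(x)1_{\cc_{b-1}(x)=c}\ll P^{-3mR_b^2}/\Omega_{b-1}.\]
\end{lemma}

The proof is by induction on $b$, and will be completed in \S\ref{weylsec}.
For the rest of this section we take $0\le b\le L$ and assume Lemma \ref{weyl}
for bands $1,\ldots,b$. When $b=0$ there are no equations, and the two lemmas
below are trivial.

Suppose that the tuple is divided as $x=(y,z)$, where $z$ may be empty. We say
that $\Sigma=\Sigma'\cup\Sigma''$ is a ``splitting'' if the patterns in
$\Sigma''$ involve $z$ alone, while no non-trivial combination of those in
$\Sigma'$ does so.
\begin{lemma}\label{reduce}
Let $k\le k_b$ and $P^{1/R_b}\le P_i\le P$. Let $\Sigma=\Sigma'\cup\Sigma''$
be a splitting of a system of height $b$, and let $|\psi(z)|\le1$.
\begin{enumerate}
\item[(i)] For any weight $w$ we have
\[\E w\psi1_\Sigma\ll\sup_\gamma|\E w\psi1_{\Sigma''}\ee(\gamma)|
+P^{-mR_b^2}/\Omega(\Sigma),\]
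where $\gamma$ runs over $P^{1/R_b}$-smooth polynomials.
\item[(ii)] If $\psi\ge0$ then
\[\E\psi1_\Sigma\ll P^{m\ep_b}\Omega(\Sigma')^{-1}\E\psi1_{\Sigma''}
+P^{-mR_b^2}/\Omega(\Sigma).\]
\end{enumerate}
\end{lemma}
In particular, on taking $z$ to be empty, we have
\begin{equation}\label{upper}
\E1_\Sigma\ll P^{m\ep_b}/\Omega(\Sigma).
\end{equation}

For the proof we work downwards through the degrees, as in \cite{BHB}. The
equation for $\pi\in\Sigma'$ is detected by integrating
$\ee(\beta_\pi\cdot(\G_e(\pi)-c_\pi))$ over a torus of measure 1. Put
$Q_e=P^{C_0^{d-e}/R_b^2}$, and call $\beta_\pi$ ``major'' if it lies in
$\M(Q_e^{C_1},P_\pi)$, where $e=\deg\pi$. Write
$\sum\beta_\pi\pi=\sum\beta_\mu\mu$. Since we have a splitting, a bounded
non-zero multiple of $\beta_\pi$ is a bounded integer combination of those
$\beta_\mu$ for which $\mu$ involves $y$ and has the degree and size of $\pi$.
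We may therefore choose $C_1\le C$ so that, if $\beta_\pi$ is not major, one
of these $\beta_\mu$ lies outside $\M(Q_e^{7d},P_\mu)$. By multiplying
denominators we may then choose $C_0$ so that any collection of major
$\beta_\pi$ of degrees greater than $e$ produces a $Q_e$-smooth polynomial.
Both $C_0$ and $C_1$ can be taken to be $d^{O(d)}$. Thus $C_0^d\le C$, and
$Q_e^6\le P^{1/R_b}$ for all $e\ge1$.

We now introduce the integrals for band $a$, taking $a=b,b-1,\ldots,1$ in
turn, and at each stage discard the part where some $\beta_\pi$ is not major.
To estimate this part let $e$ be the largest degree for which this occurs, and
apply Lemma \ref{weyl} with $Q=Q_e$. The equations of $\Sigma''$ in bands $a$
and above are absorbed into $\psi$. The equations of $\Sigma$ in the lower
bands form a system $\Sigma_0$, which allows
$O(\Omega_{a-1}/\Omega(\Sigma_0))$ values of $\cc_{a-1}$. Since
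$\Omega(\Sigma)\le P^{mCR_a}\Omega(\Sigma_0)$, the part discarded is
\[\ll P^{-3mR_a^2}/\Omega(\Sigma_0)\ll P^{-mR_b^2}/\Omega(\Sigma).\]
This proves (i). For (ii) we majorize the box by a non-negative weight, stop
after band $b$, and estimate the phases trivially. If $\Sigma'_1$ is the part
of $\Sigma'$ in band $b$, the major $\beta_\pi$ have total measure
$O(P^{mC/R_b}/\Omega(\Sigma_1'))$. We then apply (ii) with $b-1$ in place of
$b$, absorbing the equations of $\Sigma''$ in band $b$ into $\psi$. This
suffices, because $C/R_b+\ep_{b-1}\le\ep_b$ and $R_{b-1}^2\ge R_b^2+CR_b$.

Our other consequence is geometric. Let $\Sigma$ consist of monomials, with
all right-hand sides zero, and let it comprise $s$ scalar equations. These
define a variety $V(\Sigma)$. A closed subset of $V(\Sigma)$ of dimension
$kn-s-t$ will be said to have ``deficiency'' $t$, the empty set having
infinite deficiency. If all the vectors have size $B$, we define the
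``density'' of a set $S$ of integral points of $V(\Sigma)$ to be
$\Omega(\Sigma)\E1_S$.
\begin{lemma}\label{geom}
Let $\Sigma$ be as above, of height $b$, in at most $2d^2$ vectors.
\begin{enumerate}
\item[(i)] $V(\Sigma)$ has dimension $kn-s$. Suppose that $x=(y,z)$, that
$\Sigma''$ consists of the monomials in $z$ alone, and that $s'$ equations
involve $y$. Then the set of $z\in V(\Sigma'')$ whose fibre in $V(\Sigma)$ has
codimension less than $s'$ in $y$-space has deficiency at least $R_b^2$.
\item[(ii)] Let $Z\subseteq V(\Sigma)$ be a fixed closed set over $K$, of
deficiency at least $t$, where $0\le t\le R_b^2$. If $P^{3/R_b}\le B\le P$
then the integral points of $Z$ have density $O(P^{m\ep_b}B^{-mt/2})$.
\end{enumerate}
\end{lemma}

The exceptional set $Z$ in (i) is closed, since the fibres are cones. Suppose
it has finite deficiency $t$, so that its inverse image $Z'$ has deficiency at
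most $t-1$. Let $p$ be a large prime which splits completely in a Galois
extension of $\Q$ containing $K$, over which the components of $Z$ and $Z'$
are defined. Take every size to be $P=p^2$, and let $\psi$ detect the
condition that $z$ lies on $Z$ modulo $p$. We sum Lemma \ref{reduce}(ii) over
all right-hand sides divisible by $p$. The Lang--Weil estimates then give
\[p^{-m(s+t-1)}\ll p^{2m\ep_b-m(s+t)}+p^{-m(2R_b^2+s)},\]
whence $t\ge R_b^2$. The first assertion of (i) is the case in which $z$ is
empty.

For (ii) choose a prime $p\asymp B^{1/2}$ and write $x=z+py$, where $z$ has
size $B$ and $y$ has size $B/p$. Each $x$ has $\gg(B/p)^{mnk}$ such
representations. Let $\psi(z)$ detect membership of $Z$ modulo $p$, so that
$\E\psi\ll p^{-m(s+t)}$. We apply Lemma \ref{reduce}(ii) with $\Sigma''$
consisting of the monomials of $\Sigma$ written in $z$, and $\Sigma'$
consisting of all monomials in the relevant bands which involve $y$. The
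right-hand sides for $\Sigma''$ must be divisible by $p$, leaving
$O(\Omega(\Sigma)p^{-ms})$ choices. Given these, the equation for a monomial
$\mu\in\Sigma$ determines the value at a monomial of size $P_\mu/p$ in terms
of the other terms in its expansion. Thus there are
$O(\Omega(\Sigma')p^{ms}/\Omega(\Sigma))$ choices for $\Sigma'$. On summing we
find that the density is $O(P^{m\ep_b}p^{-mt}+P^{-mR_b^2})$, as required.

\section{Theorem \ref{HL} --- An Algebraic Lemma}

One can bound the strength of a form by expanding it about a smooth point of
its singular locus, as in the work of Cohen and Moshkovitz \cite{CM} and Baily
and Lampert \cite{BL}. Relative results, with exponents depending on the
degree, are given by Lampert \cite{La} and in \cite{LSZ}. We need a relative
bound which is linear. A single expansion leaves an error involving the
derivatives of the auxiliary forms, and we shall remove this by using several
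points in succession.

Let $\mathcal{H}$ be a finite set of forms over $K$ which vanish on the span
$\Pi$ of certain $K$-points $z_1,\ldots,z_{e+1}$. For $H\in\mathcal{H}$ write
\[H(x+t_1z_1+\ldots+t_{e+1}z_{e+1})=\sum_{|u|<\deg H}t^uH_u(x).\]
The forms $H_u$ also vanish on $\Pi$.
\begin{lemma}\label{alg}
Suppose that the $H_u$ form a regular sequence. Let $F$ be a form of degree
$e$. Suppose that, in the ring of formal power series at each $z_l$, the form
$F$ is congruent modulo $(\mathcal{H})$ to a sum of $\sigma$ products $gh$,
with $g$ and $h$ vanishing on $\Pi$. Then $F$ has strength at most
$(e+1)^{2e+2}\sigma$ modulo $(\mathcal{H})$.
\end{lemma}

Let $J_l$ be generated by those $H_u$ for which $u$ is non-zero and supported
in $\{1,\ldots,l\}$. We shall show by induction that
\[F\equiv\sum_{i=1}^{s_l}A_iB_i+E_l\pmod{(\mathcal{H})},\]
where the $A_i,B_i$ are forms of positive degree vanishing on $\Pi$, and $E_l$
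is a form of degree $e$ in $J_l^l$. We begin with $s_0=0$ and $E_0=F$. Since
$E_{e+1}$ must vanish, it will suffice to have
$s_{l+1}\le s_l+e(l+1)(s_l+\sigma)$.

Put $z=z_{l+1}$. As $u$ runs over indices supported in $\{1,\ldots,l\}$, the
homogeneous parts of the polynomials $H_u(z+x)$ are distinct members of our
regular sequence. In particular their linear parts are independent. Hence
\[K[[x]]/(H(z+x):H\in\mathcal{H})=K[[T,Y]],\]
where $T$ is the list of these $H_u(z+x)$ with $u\not=0$, and $Y$ is a list of
further coordinates. In this ring $E_l(z+x)$ lies in $(T)^l$, and is a sum of
$s_l+\sigma$ products $gh$ whose factors vanish on $\Pi$. We decompose the
factors according to their degree in $T$. Each piece still vanishes on $\Pi$,
because $T$ does. Discarding terms of degree less than $l$ in $T$ does not
alter the sum, and replaces $gh$ by
\[g_0h_{\ge l}+g_1h_{\ge l-1}+\ldots+g_{l-1}h_{\ge1}+g_{\ge l}h.\]
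Thus in $K[[x]]$ we have
\[E_l(z+x)=\sum g'h'+\sum_Hc_H(x)H(z+x),\]
with $(l+1)(s_l+\sigma)$ products, in each of which $g'\in(T)^a$ and
$h'\in(T)^{l-a}$ for some $a$, both factors vanishing on $\Pi$.

We now take homogeneous parts of degree $e$. Let $J$ be generated by the
homogeneous parts of the members of $T$, and $I$ by those of the $H(z+x)$. The
first sum produces at most $e(l+1)(s_l+\sigma)$ products of forms vanishing on
$\Pi$, each product lying in $J^l$. On subtracting these from $E_l\in J^l$ we
are left with an element of $J^l\cap I$. However $I$ and $J$ are generated by
disjoint parts of a homogeneous regular sequence, and $K[x]$ is free over the
subring generated by this sequence. It follows that
$J^l\cap I=J^lI\subseteq J_{l+1}^{l+1}+(\mathcal{H})$. This completes the
induction.

\section{Theorem \ref{HL} --- Exceptional Differences}

In this section and the next we fix a band $b\ge1$, and assume Lemmas
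\ref{reduce} and \ref{geom} for height $b-1$. We fix a degree $e$ in band $b$
with $r_e\ge1$, and abbreviate
\[R=R_b,\qquad r=r_e,\qquad\ep=\ep_{b-1}=R^{-5},\qquad B=P^{1/R^4}.\]
Let $H_l$ be the system of height $b-1$ consisting of the square-free
monomials in $h_1,\ldots,h_l$, with right-hand sides zero. We use the same
notation for its variety. For $h\in H_{e-1}$ the space
\[\Lambda_h=\{u:(h,u)\in H_e\}\]
is defined by a list of $\ell$ linear forms, say. We call an integral point
$h\in H_{e-1}$ of size $B$ ``good'' if the vectors $\G_e(h,u)$, with
$u\in\Lambda_h\cap\OO^n$ and $|u|\le B^2$, span $K^r$. Otherwise it is
``bad''.
\begin{lemma}\label{bad}
The bad points have density $O(B^{-mR^7})$.
\end{lemma}

We first dispose of those $h$ for which these vectors $u$ span a space of
dimension less than $n-\ell$. Put $\Omega'=\Omega(H_e)/\Omega(H_{e-1})$, all
sizes being $B$. By the box principle $\Lambda_h$ has
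$\gg B^{2mn-m\ell}/\Omega'$ integral points with $|u|\le B^2$. For the $h$ in
question these are covered by $O(B^{m(n-\ell-1)})$ sets of diameter $B$.
Taking differences we obtain $\gg B^{mn+m}/\Omega'$ points with $|u|\le B$.
Thus if these $h$ have density $\delta$, Lemma \ref{reduce}(ii) gives
$B^m\delta\ll P^{m\ep}\delta+P^{-mR^{20}}$, so that $\delta$ is negligible.
The points at which the $\ell$ forms are dependent are also negligible, by
Lemma \ref{geom}.

For each remaining bad $h$ the vectors $u$ span $\Lambda_h$. By Cramer's rule
there is therefore a non-zero $\lambda\in\OO^r$, with
$|\lambda|\ll B^{(e+1)r}$, for which
\begin{equation}\label{span}
\lambda\cdot\G_e(h,u)\mbox{ is a combination of the }\ell
\mbox{ forms in }u\mbox{ defining }\Lambda_h.
\end{equation}
Let $Y\subseteq H_{e-1}\times\mathbb{P}^{r-1}$ be the closed set of
$(h,\lambda)$ for which these $\ell+1$ linear forms are dependent.

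To apply Lemma \ref{alg} we need linear spaces in $Y$. By a ``frame'' we mean
a choice of vectors $v_{i,1},\ldots,v_{i,e+2}\in K^n$ for each $i<e$, such that
the product $\Pi$ of their spans lies in $H_{e-1}$. Its ``contractions'' are
the forms obtained from the equations of $H_e$ by replacing any proper subset
of the vectors $h_i$ which occur by vectors $v_{i,l}$. Here $h_e$ is never
replaced. The frame is ``non-degenerate'' if its contractions form a regular
sequence. This property is unaffected by a change of basis in each span. By
Lemma \ref{geom} the degenerate integral frames of size $B$ have density
$O(B^{-mR^9})$.

Let $Y^*$ be the Zariski closure of the union of all those sets
$\Pi\times\{\lambda\}\subseteq Y$ in which $\Pi$ comes from a non-degenerate
frame and $\lambda$ is defined over $K$. Let $Z^*$ be its projection to
$H_{e-1}$. These sets do not depend on $P$. We claim that $Z^*$ has deficiency
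at least $3R^7$.

Suppose not, and let $Y_1$ be a component of $Y^*$ of maximal dimension. By
generic smoothness, one of the sets $\Pi\times\{\lambda\}$ contains a point
which lies on $Y_1$ and on no other component, and at which the fibre $Z$ of
$Y_1$ over $\lambda$ is smooth. Then $\Pi\subseteq Z$, and at a general point
of $\Pi$ the variety $Z$ is smooth, of dimension at least $\dim Y_1-r$. After
a general change of bases we may assume that this holds at each of the points
$z_l=(v_{1,l},\ldots,v_{e-1,l})$.

Since the linear contractions are independent, the equations of $H_{e-1}$ have
independent gradients at $z_l$, and the $\ell$ linear forms are independent
there. Thus $Z$ is defined in $H_{e-1}$ near $z_l$ by functions
$g_1,\ldots,g_\sigma$ with $\sigma\le4R^7$. Moreover (\ref{span}) holds on $Z$
near $z_l$, with coefficients which are regular functions. Consequently, near
$(z_l,0)$, the form $\lambda\cdot\G_e(h_1,\ldots,h_e)$ is congruent modulo the
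equations of $H_e$ to $\sum g_jg'_j$, with each $g'_j$ linear in $h_e$. All
these factors vanish on $\Pi\times\{0\}$. We may therefore apply Lemma
\ref{alg} to the points $(z_l,0)$ with $l\le e+1$. The forms $H_u$ are sums of
disjoint non-empty sets of contractions, and so they form a regular sequence.
Setting $h_1=\ldots=h_e$ in the conclusion, we find that $\lambda\cdot\G_e$
has strength at most $CR^7$ modulo the forms in the lower bands. This
contradicts regularity, and proves the claim.

By Lemma \ref{geom}(ii) we may now ignore the points of $Z^*$. Suppose that
the bad points which still remain have density at least $B^{-mR^7}$, with $P$
large. Then there is a single $\lambda$, and a set $S$ of density at least
$B^{-2mR^7}$, disjoint from $Z^*$, on which (\ref{span}) holds. We shall find a
frame with vectors $k_{i,1},\ldots,k_{i,e+1},t_i$ such that
\begin{equation}\label{box}
h\in S\quad\mbox{whenever each }h_i\mbox{ is of the shape }k_{i,l}
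\mbox{ or }k_{i,l}+t_i.
\end{equation}
We treat the indices $i$ in turn. Keeping the other vectors fixed, we use
Cauchy's inequality to count pairs $h_i,h_i+t_i$. Keeping $t_i$ fixed as well,
we then use H\"older's inequality to count $(e+1)$-tuples of values of $h_i$.
In each case the fixed vectors satisfy a system of monomial equations, so that
their number is bounded by (\ref{upper}), and each new copy of $h_i$
multiplies $\Omega$ by the same factor. Thus a density $\delta$ is replaced by
a density $\gg(\delta P^{-m\ep})^{2e+2}$. It follows that the frames
satisfying (\ref{box}) have density $\gg B^{-mCR^7}$, so that one of them is
non-degenerate.

For this frame we extend (\ref{span}) to arbitrary non-trivial combinations of
the frame vectors, one index $i$ at a time. Fix the other entries of $h$, drop
the suffix $i$, and work modulo those of the $\ell$ forms which do not involve
$h_i$. Write $\Phi(v)$ for the linear form $\lambda\cdot\G_e$ with $h_i=v$,
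and $\Phi_a(v)$ for the remaining forms defining $\Lambda_h$. By
non-degeneracy the $\Phi_a(k_l)$ and $\Phi_a(t)$ are all independent. We are
given that $\Phi(v)=\sum c_a(v)\Phi_a(v)$ for $v=k_l$ and $v=k_l+t$. Hence
\[\Phi(t)=\sum_a\big(c_a(k_l+t)-c_a(k_l)\big)\Phi_a(k_l)
+\sum_ac_a(k_l+t)\Phi_a(t)\]
for every $l$. Comparing different values of $l$ we see that all the
$c_a(k_l)$ and $c_a(k_l+t)$ have a common value $c_a$. Thus
$\Phi=\sum c_a\Phi_a$ on the whole span, as required. We conclude that
$\Pi\times\{\lambda\}\subseteq Y$, whence $\Pi\subseteq Z^*$. This is
impossible, since $\Pi$ meets $S$, and Lemma \ref{bad} follows.

\section{The Proof of Lemma \ref{weyl}}\label{weylsec}

We retain the notation of the previous section, noting that $B\le Q^{1/R^2}$.
Let $\mu=x_{i_1}\ldots x_{i_e}$, with $\psi$ independent of $x_{i_1}$. Let
$\kappa$ be the product of the factorials of the exponents in $\mu$, and let
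$q$ be the denominator of $\gamma$.

We begin by finding integers $n_a$ with $1\le2^{n_a}\le P_{i_a}/Q^6$ such that
\begin{equation}\label{minor}
\beta':=\kappa q^e2^{n_1+\ldots+n_e}\beta\not\in\M(Q,Q^3).
\end{equation}
Suppose this is impossible, and put $\beta_0=\kappa q^e\beta$. The sum of the
$n_a$ takes every value $0\le l\le l_0$, where $2^{l_0}\gg P_\mu Q^{-6e}$. For
each $l$ we have $|q_l2^l\beta_0-a_l|\le Q^{-2}$, with $0<|q_l|\le Q$ and
$a_l\in(\mathfrak{d}^{-1})^r$. The lattice vector $2q_{l+1}a_l-q_la_{l+1}$ is
then $O(Q^{-1})$, and must vanish. Thus $a_l/(2^lq_l)$ is independent of $l$,
whence $\|q_0q_{l_0}\beta_0\|\le Q^{-1}2^{-l_0}$. This places $\beta$ in
$\M(Q^{7d},P_\mu)$, contrary to hypothesis.

We now introduce vectors $j_1,\ldots,j_{e-1}$ of size $B$, and $j_e$ of size
$Q^4$. Let $x^j$ be obtained from $x$ by adding $q2^{n_a}j_a$ to $x_{i_a}$, for
each $a$. We replace $x$ by $x^j$ in our sum, and average over each $j_a$ with
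a fixed non-negative weight $w_a$. We also insert a non-negative weight
$w_0(x)$ which is 1 wherever the summand is non-zero. By (\ref{smooth}), the
factor $w(x^j)\ee(\gamma(x^j)-\gamma(x))$ is given by a smooth function of the
normalized $j_a$, with derivatives bounded uniformly in $x$. We expand this in
a Fourier series. The only term of $\beta\cdot\G_e(\mu)+\phi$ which involves
every $j_a$ is $\beta'\cdot\G_e(j_1,\ldots,j_e)$. It therefore suffices to
estimate
\[T_0=\E\,\nu_0\,w_0(x)\,\ee(\beta'\cdot\G_e(j_1,\ldots,j_e))
\prod_{a=1}^ew_a(j_a)f_a(x,j),\]
where $|f_a|\le1$, the function $f_a$ is independent of $j_a$, and $\nu_0$
detects the condition $\cc_{b-1}(x^j)=c$.

The solutions of this condition are very sparse, so we shall use Cauchy's
inequality with weights, somewhat as in Green and Tao \cite{GT}. Let $j_a'$ be
a copy of $j_a$. We regard the coordinates of $\cc_{b-1}(x,j,j')$ as
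independent variables, each uniformly distributed over the integers in a box
of the appropriate order containing all the values it actually takes. If
$\nu\ge0$ is a function of these coordinates we write $\overline{\nu}$ for its
mean. Then (\ref{upper}) shows that
\begin{equation}\label{model}
\E\nu\ll P^{m\ep}\overline{\nu}.
\end{equation}
Each coordinate of $\cc_{b-1}(x^j)$ is the corresponding coordinate of
$\cc_{b-1}(x)$, plus a combination of coordinates involving $j$. Thus $\nu_0$
is such a function, and $\overline{\nu_0}\ll1/\Omega_{b-1}$, where
$\Omega_{b-1}$ refers to the original tuple $x$. We may assume that
$\overline{\nu_0}>0$.

For $a=1,\ldots,e$ let $m_a$ be the mean of $\nu_{a-1}$ over the coordinates
which involve $j_a$, and put
\[\nu_a=\nu_{a-1}(j_a)\nu_{a-1}(j_a')/m_a,\]
with $\nu_a=0$ if $m_a=0$. Then
$\overline{\nu_a}=\overline{m_a}=\overline{\nu_0}$. At the $a$-th step we
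multiply and divide by $m_a^{1/2}$, and apply Cauchy's inequality with $j_a$
as the inner variable. This eliminates the factors coming from $f_a$, and
(\ref{model}) gives $|T_{a-1}|^2\ll P^{m\ep}\overline{\nu_0}\,|T_a|$. The final
sum is
\[T_e=\E\,\nu_e\,w^*\,\ee(\beta'\cdot\G_e(h_1,\ldots,h_e)),\]
where $h_a=j_a'-j_a$ and $w^*$ is a weight.

Call a monomial in $x,j,j'$ ``unmixed'' if there is no $a$ for which it
contains both $j_a$ and $j_a'$. The function $\nu_e$ depends only on the
values at unmixed monomials. Fixing these values produces a system $\Sigma$ of
height $b-1$, and the sum of $\nu_e$ over all choices is
$O(\overline{\nu_0}\,\Omega(\Sigma))$. We shall show, whenever $\nu_e\not=0$,
that
\begin{equation}\label{goal}
\E\,w^*1_\Sigma\,\ee(\beta'\cdot\G_e(h_1,\ldots,h_e))
\ll P^{m\ep}B^{-mR^7}/\Omega(\Sigma).
\end{equation}
It will follow that $T_0\ll\overline{\nu_0}P^{m\ep}P^{-mR^3/2^e}$, which is
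enough for the lemma.

We may assume that $\Sigma$ has a solution. Since $\nu_e\not=0$, the list
$\cc_{b-1}(x^j)$ is then unchanged when any of the $j_a$ are replaced by
$j_a'$. Take its coordinate for a monomial $\prod_{a\in I}x_{i_a}$, and
difference with respect to each $a\in I$. The result is a non-zero multiple of
$\G_{|I|}(\prod_{a\in I}h_a)$, which therefore vanishes. Hence $\Sigma$ is
equivalent to $\Sigma'\cup H_e$, where $\Sigma'$ is obtained by omitting the
square-free monomials in $j'$ alone. In the variables $y=(x,j)$ and
$z=(h_1,\ldots,h_e)$ this is a splitting. Indeed, if a polynomial $g(j'-j)$
contains only unmixed monomials then $g$ is linear in each variable, and so
$g$ is determined by the coefficients of the omitted monomials.

It follows that we also have a splitting with $z=(h_1,\ldots,h_{e-1})$ and
$\Sigma''=H_{e-1}$. Lemmas \ref{reduce}(ii) and \ref{bad} then show that the
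terms for which $h=(h_1,\ldots,h_{e-1})$ is bad make an acceptable
contribution to (\ref{goal}).

To the remaining terms we apply Lemma \ref{reduce}(i), with $\Sigma''=H_e$. It
now suffices to show that
\begin{equation}\label{last}
\sum_{h_e\in\Lambda_h\cap\OO^n}w^*\,\ee(\beta'\cdot\G_e(h,h_e)+\gamma')
\ll_NP^{-N}
\end{equation}
for every $N$, when $h$ is good, the other vectors are fixed, and $\gamma'$ is
$B$-smooth, with denominator $q'$ say. Choose integral
$u_1,\ldots,u_r\in\Lambda_h$, with $|u_i|\le B^2$, so that the vectors
$\G_e(h,u_i)$ have determinant $\Delta\not=0$. Their entries are
$O(B^{e+1})$, and $B^{(e+1)r+1}\le Q^{1/2}$. If we had
$\|q'\beta'\cdot\G_e(h,u_i)\|\le Q^{-3}$ for every $i$, Cramer's rule would
give $\|q'\Delta\beta'\|\le Q^{-2}$, contradicting (\ref{minor}). Hence there
is a vector $v=\omega q'u_i$, with $\omega$ in a fixed integral basis, for
which ${\rm Tr}(\beta'\cdot\G_e(h,v))$ is at distance $\gg Q^{-3}$ from $\Z$.

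We divide the sum (\ref{last}) into progressions $h_e+tv$ with $t\in\Z$. By
(\ref{smooth}) the factor $w^*\ee(\gamma')$ is given by a smooth function of
$t$, supported on an interval of length $O(Q^4)$, whose $l$-th derivative is
$O_l((B^3/Q^4)^l)$. Poisson summation shows that each progression contributes
$O_l(Q^4(B^3/Q)^l)$, for every $l$. This proves (\ref{last}), and completes
the induction. Thus Lemmas \ref{weyl}, \ref{reduce} and \ref{geom} hold for
every $b$.

\section{The Proof of Theorem \ref{HL}}

We first apply Lemma \ref{geom}(i), with $b=L$, to the monomials $z^e$, and
then to the monomials $z^e$ and $z^{e-1}y$ together. This shows that $X$ is a
complete intersection, and that the Jacobian matrix has full rank outside a
subset of codimension at least 2. Hence $X$ is geometrically normal. Being a
cone it is connected, and so it is geometrically integral.

The singular series need not converge absolutely, so we shall construct the
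main term one degree at a time. Let $X_e$ be defined by the forms of degree at
most $e$, and let $D_e$ be the sum of their degrees. Let $\Xi_e$ be the group
of pairs $\xi_e=(\theta,\rho)$, with $\theta\in K_\infty^{r_e}$ and
$\rho\in(K/\mathfrak{d}^{-1})^{r_e}$. This is dual to
$(K_\infty\times\widehat{\OO})^{r_e}$. Define ${\rm ht}(\xi_e)$ to be the
least value of $\max(|q|,|q\theta|)$, for non-zero $q\in\OO$ with $q\rho=0$.
The set on which ${\rm ht}\le T$ has measure $O(T^{m(r_e+1)})$.

For $\xi=(\xi_{e+1},\ldots,\xi_d)$ define a function on
$K_\infty^n\times\widehat{\OO}^n$ by
\[\chi_\xi(x,x')=\prod_{i>e}\ee(\theta_i\cdot\G_i(x)+\rho_i\cdot\G_i(x')),\]
and put
\[S_e(\xi)=P^{-m(n-D_e)}\sum_{x\in X_e\cap\OO^n}W(x/P)\chi_\xi(x/P,x).\]
Let $U_e=P^{(20d)^{-e}}$, and let $\kappa_e=R_b^2-3eR_b$, where $b$ is the
band of $e$, and $b=0$ if $e=1$.
\begin{lemma}\label{limit}
For $1\le e\le d$ there is a finite measure $\tau_e\ge0$ of compact support on
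$K_\infty^n\times\widehat{\OO}^n$, which is either zero or a product over the
places of $K$, such that
\[S_e(\xi)=\int\chi_\xi\,d\tau_e+O(P^{-m\kappa_e})\]
whenever ${\rm ht}(\xi_i)\le U_i$ for all $i>e$.
\end{lemma}

For $e=1$ we take $W$ times Haar measure. The phase is $U_1$-smooth, so the
result follows from (\ref{smooth}), on dividing the sum into classes modulo
the denominator and applying Poisson summation.

For the induction step we detect $\G_e(x)=0$ by an integral over $\beta$. The
map $\xi_e\mapsto\beta=\rho+\theta P^{-e}$ takes the set
${\rm ht}(\xi_e)\le U_e$ onto $\M(U_e,P^e)$. It is injective there, as one
sees by multiplying by the product of two denominators. If
$\beta\not\in\M(U_e/2,P^e)$ we apply Lemma \ref{weyl} with $k=1$ and
$Q=U_e^{1/(8d)}$, detecting the equations of smaller degree in band $b$ by
further integrals. This shows that the corresponding sum $S_{e-1}$ is
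$O(P^{-2mR_b^2})$. Write $\widehat\tau(\xi_e)$ for the integral of
$\chi_{(\xi_e,\xi)}$ against $\tau_{e-1}$. Since
$\kappa_{e-1}\ge\kappa_e+3R_b$ we obtain
\[S_e(\xi)=\int_{{\rm ht}(\xi_e)\le U_e}\widehat\tau(\xi_e)\,d\xi_e
+O(P^{-m\kappa_e}).\]
When ${\rm ht}(\xi_e)>U_e$ we replace $P$ by the larger value $P'$ for which
${\rm ht}(\xi_e)=U_e$. Both our estimates for $S_{e-1}$ then apply, and
comparing them gives $\widehat\tau(\xi_e)\ll(P')^{-m(\kappa_e+3R_b)}$. Thus
$\widehat\tau$ is integrable over $\Xi_e$, and the integral may be completed
with error $O(P^{-m\kappa_e})$.

Now let $k_N$ be an approximate identity on
$(K_\infty\times\widehat{\OO})^{r_e}$, formed from Gaussians at the infinite
places and the normalized characteristic function of the multiples of $N!$. By
Fourier inversion and dominated convergence, the integral of $\chi_\xi$
against $k_N(\G_e)\tau_{e-1}$ tends to $\int\widehat\tau$. In particular these
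measures have bounded mass. We take $\tau_e$ to be a weak limit of a
subsequence. This is zero or a product measure, and the lemma follows.

The case $e=d$ gives the asymptotic formula, with $c_X$ equal to the mass of
$\tau_d$. Suppose finally that $X$ has a non-singular point $x_v$ at each
place $v$. By homogeneity we may take $x_v$ integral for finite $v$, and in
the region where $W$ is positive for infinite $v$. We show by induction that
$\tau_e\not=0$, and that its factor at $v$ has a positive continuous density
on the manifold $X_e(K_v)$ near $x_v$. Normalize the factors of $\tau_{e-1}$
to have mass 1, and let $f_v$ be the Fourier transform of the image under
$\G_e$ of the factor at $v$. We have seen that $\prod f_v$ is integrable.
Since $f_v(0)=1$, each $f_v$ is integrable, and the mass of $\tau_e$ is a
positive multiple of the absolutely convergent product $\prod_v\int f_v$. Here
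$\int f_v$ is the value at 0 of the continuous density of the image measure.
This is positive, because $\G_e$ is a submersion on $X_{e-1}(K_v)$ at $x_v$.
The same fact shows that the limit measure has the required form near $x_v$.
Hence $c_X>0$, and Theorem \ref{HL} is proved.

\section{The Proof of Theorem \ref{main}}

We may assume that $d\ge2$. Let $\K$ be obtained from $K$ by adjoining all
roots of unity, and take $R=2^{A_0d^3}r$. We begin with the regularization
process of Lampert and Ziegler \cite{LZ}, carried out over $\K$, with any
linear forms placed below band 1. Suppose that some non-trivial combination of
forms of the same degree in band $b$ is congruent, modulo the forms below that
band, to a sum of at most $R_b^8$ products. We then delete one of the forms
involved, and adjoin a factor of least degree from each product. The new forms
have degree at most $2^{b-1}$, and any zero of the new system is a zero of the
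old one.

This process terminates. Moreover, since $r+\sum_{a>b}R_a^9\le R_b$, downward
induction shows that at most $R_b$ forms of degree greater than $2^{b-1}$ ever
appear, and at most $R_0$ forms in all. On restricting to the space where the
linear forms vanish we obtain an $R$-regular system over $\K$. If $n>dR_0$ the
number of variables remaining exceeds the sum of the degrees. This condition
holds under the hypothesis of Theorem \ref{main}, because $R_0=R^{10^L}$ and
$10^L\le10d^4$.

Changing notation, we have a variety $X\subseteq\mathbb{A}^n$ with $n>D$,
defined by $s$ forms, and we may assume that $s\ge1$. We enlarge $K$ inside
$\K$ so that it contains $\sqrt{-1}$ and the coefficients. The system is then
$R$-regular over every finite extension of $K$ in $\K$.
\begin{lemma}\label{local}
For each finite place $v$ the variety $X$ has a non-singular point over a
finite unramified extension of $K_v$.
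\end{lemma}
The theorem follows easily from this. Since $X$ is geometrically integral, the
Lang--Weil estimates and Hensel's Lemma provide non-singular points at all but
finitely many places. The extensions required at the other places are
generated by roots of unity. After adjoining these to $K$ we have non-singular
points everywhere locally, and Theorem \ref{HL} produces infinitely many
integral points on $X$.

To prove Lemma \ref{local} we combine Lang's dimension count \cite{Lang} with
the familiar use of resolution of singularities to estimate volumes, for which
see Igusa \cite{Ig} and Musta\c{t}\u{a} \cite{Mu}. Let $F$ be the maximal
unramified extension of $K_v$, with uniformizer $\varpi$, and let $F_q$ be the
intermediate field with $q$ residue classes. Let $I$ be the ideal generated by
the $2s$ forms $G(x)$ and $\nabla G(x)\cdot u$, where $G$ runs over our
system. Write $V_q(N)$ for the measure of the set of integral $(x,u)$ over
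$F_q$ at which all these forms are divisible by $\varpi^N$.

We first observe that
\begin{equation}\label{vu}
V_q(N)\ll_qq^{-(2s-1/4)N}.
\end{equation}
Indeed $F_q$ is the completion at a prime $\mathfrak{p}$ of a finite extension
$K'\subset\K$ of $K$. Apply (\ref{upper}) over $K'$ to the monomials $x^e$ and
$x^{e-1}u$, with both sizes equal to $P$, where $P^{[K':\Q]}=q^{2N}$. The
lattice $\mathfrak{p}^N$ has a fundamental domain of diameter $O(P^{1/2})$.
Summing over right-hand sides in $\mathfrak{p}^N$ therefore gives
$V_q(N)\ll q^{2N\ep_L-2sN}$, and (\ref{vu}) follows.

Suppose now that $X$ has no non-singular point over $F$. The residue classes
of integers of $F$ modulo $\varpi^N$ form an affine space of dimension $N$
over the residue field, on which the ring operations are polynomial (Greenberg
\cite{G1}). The congruences $G(x)\equiv0$ amount to $sN$ equations, and have
the solution $x=0$, so they define a set of dimension at least $(n-s)N$. At
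any solution every $s\times s$ minor of the Jacobian has valuation at least
$N/2$, by Hensel's Lemma. Hence the congruences $\nabla G(x)\cdot u\equiv0$
define a set of dimension at least $(n-s)N+N/2$. By the Lang--Weil estimates
it follows that for each $N$ there is a $q$ with
\begin{equation}\label{vl}
V_q(N)\ge q^{-(2s-1/2)N-1}.
\end{equation}

Take a log resolution $Y\to\mathbb{A}^{2n}$ of $I$ over $K_v$, with smooth
divisors $E_i$. Let $E_i$ have multiplicity $a_i$ in $I$ and $b_i-1$ in the
Jacobian, and put $\theta=2s-1/3$. Suppose that some $E_i$ with
$b_i\le\theta a_i$ has a point over $F$. Then, for some $q$, it has a point
over $F_q$ lying on no other divisor. Changing variables near this point, and
using homogeneity to return to the unit ball, we find that
$V_q(N)\gg_qq^{-\theta N}$. This contradicts (\ref{vu}).

Thus $b_i>\theta a_i$ whenever $E_i(F)$ is non-empty. Cover $Y$ by finitely
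many affine open sets with \'etale coordinates $y_j$, in which $I$ and the
Jacobian are given by units times monomials. The $F$-points above the unit
ball form a bounded set, by properness, and this is a union of bounded subsets
of the charts \cite[\S1.1]{BLR}. On each of these the valuations of the units
are bounded, and those of the $y_j$ are bounded below. Greenberg's theorem
\cite{G2} states that a system of equations over the integers of $F$ is
soluble if it is soluble modulo every power of $\varpi$. Hence the valuation
of $y_j$ is also bounded above if $y_j$ defines a divisor with no $F$-point.
Finally, the coordinate maps have fibres of bounded size. Writing $|I|$ for
the largest normalized absolute value of the generators, we conclude from the
change of variables formula that the integral of $|I|^{-\theta}$ over the unit
ball in $F_q^{2n}$ is at most $q^c$, with $c$ independent of $q$. Therefore
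$V_q(N)\le q^{c-\theta N}$ for all $q$ and $N$. For large $N$ this contradicts
(\ref{vl}). This establishes Lemma \ref{local}, and with it Theorem
\ref{main}.

\end{document}
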